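\documentclass[11pt, a4paper]{amsart}

\usepackage{amsfonts, amsthm, amsmath, amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand\QQ{\mathbb{Q}}
\newcommand\CC{\mathbb{C}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\EE{\mathbb{E}}
\newcommand\OO{\mathcal{O}}
\newcommand\BB{\mathcal{B}}
\newcommand\UU{\mathcal{U}}
\newcommand\LL{\mathcal{L}}
\newcommand\MM{\mathfrak{M}}
\newcommand\Sing{\mathfrak{S}}
\newcommand\Int{\mathfrak{I}}
\newcommand\bg{\boldsymbol{\gamma}}
\newcommand\dd{\,\mathrm{d}}
\newcommand\al{\alpha}
\newcommand\ep{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\diag}{diag}

\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
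\numberwithin{equation}{section}

\begin{document}

\title[Five squares in a central simple algebra]
{The Hardy--Littlewood formula for five squares in a central simple algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  The Hardy--Littlewood asymptotic formula holds for sums of five
  squares in any order of a central simple algebra of degree at least
  $3$ over a number field, and for sums of seven squares in degree
  $2$. Both numbers are optimal.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

Let $D$ be a central simple algebra of degree $d\ge 2$ over a number
field $K$, and let $\OO\subset D$ be a $\ZZ$-order. Put $r:=[K:\QQ]$ and
$N:=rd^2$. A basis identifies $\OO$ with $\ZZ^N$ and
$D\otimes_\QQ\RR$ with $\RR^N$. Consider the equation
\begin{equation}\label{eq:main}
  F(\bg):=L_1(\gamma_1^2)+\dots+L_n(\gamma_n^2)=m,
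\end{equation}
where $m\in\OO$ and the $L_i:\OO\to\OO$ are injective additive maps,
for example multiplications by $\pm1$.

Fix boxes $\BB_1,\dots,\BB_n\subset\RR^N$ of positive volume, with
product $\BB$. For $P\ge 1$, we count solutions by
\[R(m;P):=\#\{\bg\in\OO^n\cap P\BB\mid F(\bg)=m\}.\]
Our main result is an asymptotic formula for this number.

\begin{theorem}
  Assume that $n\ge5$ if $d\ge3$, and that $n\ge7$ if $d=2$. There is
  a $\delta>0$ such that, uniformly in $m\in\OO$,
  \[R(m;P)=\Sing(m)\,\Int(m/P^2)\,P^{(n-2)N}+O(P^{(n-2)N-\delta}).\]
  Here $\Sing(m)$ is the absolutely convergent product of the densities
  \[\sigma_p(m)=\lim_{k\to\infty}
  \frac{\#\{\bg\in(\OO/p^k\OO)^n\mid F(\bg)\equiv m\}}{p^{(n-1)Nk}}\]
  over all primes $p$, and
  \[\Int(\mu)=\lim_{\eta\to0}
  \frac{\vol\{\bg\in\BB\mid F(\bg)-\mu\in[-\eta,\eta]^N\}}{(2\eta)^N}.\]
  For no $\OO$ can the lower bound on $n$ be reduced.
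\end{theorem}

The closest earlier work is by Arala, Getz, Hou, Hsu, Li and Wang
\cite{AGHHLW}. They treat $\gamma_1^2\pm\dots\pm\gamma_n^2=0$ for
$n\ge9$ in a maximal order of a quaternion algebra over $\QQ$ that is
ramified at $2$ and $\infty$. They use a smooth weight and obtain the
error term $O(P^{3n+\ep})$, which is stronger than ours. They leave
the case $d\ge3$ open, with the tentative guess that their method
might reach $n>4d$.

In coordinates, \eqref{eq:main} is a system of $N$ quadratic equations
in $nN$ variables. The theorem of Rydin Myerson \cite{RM}, which
improves on that of Birch \cite{Birch}, applies if every non-trivial
real linear combination of the forms has rank greater than $8N$. This
requires $n\ge17$ for quaternion algebras over $\QQ$, and $n>4d+4$ for
$M_d(\QQ)$; see \cite[\S1]{AGHHLW}. Kim and Yeon \cite{KY} have
recently shown that $4N+1$ variables suffice for a smooth complete
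intersection of $N$ quadrics. Our system is never smooth, since it is
singular at $(\nu,0,\dots,0)$ for every non-zero
$\nu\in D\otimes_\QQ\CC$ with $\nu^2=0$.

Vaserstein \cite{Vas} showed that every element of $M_d(\ZZ)$ is a sum
of three squares if $d\ge2$. Together with the theorem, this gives
representations whose entries have the smallest possible order of
magnitude.

\begin{corollary}
  For $d\ge3$, there is a constant $C_d$ with the following
  property. If $m\in M_d(\ZZ)$ and $P\ge C_d(1+\max|m_{ij}|)^{1/2}$,
  then $m$ has $\asymp_d P^{3d^2}$ representations as a sum of five
  squares of integral matrices with entries in $[-P,P]$.
\end{corollary}

The theorem rests on a sharp mean value estimate. For $d\ge3$, it is
Hypothesis~K$^*$ for squares in $\OO$, which is false for quaternions
\cite[\S1]{AGHHLW}. We prove it with the height functions of Eskin,
Margulis and Mozes \cite{EMM}, which were applied to theta sums in
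\cite{BGHM}. They require a real integral estimate that is uniform
under all linear changes of variables. We obtain this from
Berndtsson's complex Pr\'ekopa theorem \cite{Ber1}, used much as the
convexity of the Ding functional is used in K\"ahler geometry
\cite{Ber3}. The mean value estimate is stated in
Section~\ref{sec:bilinear}, which ends with a plan of its proof. That
proof occupies Sections~\ref{sec:gauss} to~\ref{sec:second}, and
Section~\ref{sec:final} derives the theorem and the corollary.

\section{A bilinear equation}\label{sec:bilinear}

Throughout, we write
\[s:=\begin{cases}2,&d\ge3,\\3,&d=2,\end{cases}\qquad
x\circ y:=xy+yx,\qquad \UU:=[-\tfrac12,\tfrac12]^N,\]
and $e(t):=e^{2\pi it}$. The Euclidean or Hermitian norm is denoted by
$|\cdot|$. Implied constants may depend on $\OO$, $F$, $\BB$, on an
arbitrarily small $\ep>0$, and on the parameter $\sigma\in(0,1)$ used
below.

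Let $M(P)$ be the number of $x_1,y_1,\dots,x_s,y_s\in\OO$ of norm at
most $P$ with
\begin{equation}\label{eq:bilinear}
  x_1\circ y_1+\dots+x_s\circ y_s=0.
\end{equation}

\begin{lemma}\label{lem:mean}
  We have $M(P)\ll P^{(2s-2)N+\ep}$.
\end{lemma}

We begin by expressing $M(P)$ in terms of lattices. For
$\al\in\CC^N$, define the symmetric matrix $A_\al$ by
\[y\cdot A_\al x=\al\cdot(x\circ y).\]
It is linear in $\al$, and integral for $\al\in\ZZ^N$. For $T>0$ and
real $\al$, define automorphisms of $\RR^{2N}=\RR^N\oplus\RR^N$ by
\[a_T(x,\xi):=(x/T,T\xi),\qquad u_\al(x,\xi):=(x,\xi+A_\al x).\]
They satisfy
\begin{equation}\label{eq:commute}
  u_\al a_T=a_Tu_{\al/T^2}.
\end{equation}
Poisson summation in $y$ gives
\[\Theta(\al):=\sum_{x,y\in\ZZ^N}e^{-\pi(|x|^2+|y|^2)/P^2}e(y\cdot A_\al x)
=P^N\sum_{v\in a_Pu_\al\ZZ^{2N}}e^{-\pi|v|^2},\]
and $M(P)\ll\int_\UU\Theta(\al)^s\dd\al$ by orthogonality.

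For a lattice $\Lambda\subset\RR^{2N}$, put
\[h(\Lambda):=\max_\Delta\,\covol(\Delta)^{-1}.\]
Here $\Delta$ runs over the primitive subgroups of $\Lambda$, the
covolume is taken in the span of $\Delta$, and $\covol(0):=1$. Let
$\lambda_j$ be the successive minima of $\Lambda$. A ball of radius
$\rho\ge1$ about $0$ contains
$O(\prod_j(1+\rho/\lambda_j))$ lattice points, and
$\prod_{\lambda_j\le1}\lambda_j^{-1}\le h(\Lambda)$. Hence
$\sum_{v\in\Lambda}e^{-\pi|v|^2}\ll h(\Lambda)$, so that
\begin{equation}\label{eq:height}
  M(P)\ll P^{sN}\int_\UU h(a_Pu_\al\ZZ^{2N})^s\dd\al.
\end{equation}

For a linear map $Z$ between Euclidean or Hermitian spaces, define
\[\Psi(Z):=\det(1+Z^*Z)^{-1}=\det(1+ZZ^*)^{-1}\in(0,1].\]
By the Cauchy--Binet formula, $1/\Psi(Z)$ is the sum of the squared
absolute values of all minors of $Z$, including the empty minor $1$.

The plan is to bound the average of $\Psi(\tau g_2A_\al g_1)$ over
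$\al$, with a sharp dependence on the scalar $\tau$ and on the
determinants of the matrices $g_1,g_2$. We do this first for $\Psi^2$
and complex $\al$ in Section~\ref{sec:complex}. There, convexity
reduces the problem to those $g_1,g_2$ that commute with unitary
conjugation, and these are covered by the computations of
Section~\ref{sec:gauss}. In Section~\ref{sec:real}, we return to real
$\al$. This controls the covolume of a single $\Delta$ on average in
Section~\ref{sec:first}. An iteration then bounds the integral in
\eqref{eq:height} in Section~\ref{sec:second}.

\section{Gaussian matrices}\label{sec:gauss}

Let $V:=M_d(\CC)$ with $|x|^2=\tr(x^*x)$, and let $E_{ij}$ be the
matrix units. We write $\EE_x$ for integration against
$e^{-\pi|x|^2}\dd x$ over a Hermitian space. For $0<\theta<2$ and
vectors $b\ne0$ and $c$, projection onto $\CC b$ shows that
\begin{equation}\label{eq:onevar}
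  \int_\CC e^{-|t|^2}|tb+c|^{-\theta}\dd t\ll_\theta|b|^{-\theta}.
\end{equation}

We need the Schur decomposition of a Gaussian matrix; see \cite{Gin}
and \cite[\S\S6.3--6.4]{HKPV}. It says that $x\in V$ has the
distribution of
\begin{equation}\label{eq:ginibre}
  U(\diag(\lambda)+\Xi)U^*,
\end{equation}
with independent $U,\lambda,\Xi$. Here $U$ is Haar distributed in
$\mathrm U(d)$, the matrix $\Xi$ is strictly upper triangular with
density $e^{-\pi|\Xi|^2}$, and the density of $\lambda\in\CC^d$ is
proportional to
$e^{-\pi|\lambda|^2}\prod_{i<j}|\lambda_i-\lambda_j|^2$.

For $x\in V$ with eigenvalues $\lambda_i$, define
\[J_x:V\to V,\quad y\mapsto x\circ y,\qquad
f(x):=\det J_x=\prod_{i,j}(\lambda_i+\lambda_j).\]
For $a\ge0$, let $\pi_a:V\to V$ be the linear map that multiplies
scalar matrices by $a$ and fixes the matrices of trace zero.

\begin{lemma}\label{lem:det}
  For $0<\sigma<1$ and $a\ge1$, we have
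  $\EE_x|f(\pi_ax)|^{-\sigma}\ll a^{-\sigma}$.
\end{lemma}

\begin{proof}
  The eigenvalues of $\pi_ax$ are
  $\mu_i=\lambda_i+\frac{a-1}d\sum_j\lambda_j$, so
  $\mu_i-\mu_j=\lambda_i-\lambda_j$. For even $d$, Schur's Pfaffian
  identity \cite[III.8, Example~5]{Mac} reads
  \[\prod_{i<j}\frac{\mu_i-\mu_j}{\mu_i+\mu_j}
  =\Pf\left(\frac{\mu_i-\mu_j}{\mu_i+\mu_j}\right)_{i,j}.\]
  For odd $d$, we apply it after appending $\mu_{d+1}=0$. Expanding
  the Pfaffian gives
  \[|f(\pi_ax)|^{-\sigma}\prod_{i<j}|\lambda_i-\lambda_j|^2
  \ll(1+|\lambda|)^{d^2}\prod_{i=1}^d|\mu_i|^{-\sigma}
  \sum_{\mathcal M}\prod_{\{i,j\}\in\mathcal M}|\mu_i+\mu_j|^{-2\sigma},\]
  where $\mathcal M$ runs over the sets of $\lfloor d/2\rfloor$
  disjoint pairs in $\{1,\dots,d\}$. For each pair, we use
  $|\mu_i\mu_j|^{-\sigma}\le|\mu_i|^{-2\sigma}+|\mu_j|^{-2\sigma}$. By
  symmetry, we are left with
  \[\int_{\CC^d}e^{-|\lambda|^2}\prod_{j=1}^d|\ell_j|^{-\theta_j}\dd\lambda,
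  \qquad
  \ell_j:=\begin{cases}\mu_j,&j\text{ odd},\\
    \mu_{j-1}+\mu_j,&j\text{ even},\end{cases}\]
  where $\theta_j=2\sigma$, except that $\theta_d=\sigma$ for odd $d$.

  The linear map $\lambda\mapsto(\ell_j)_j$ has determinant $a$, and
  its inverse has norm $O(1)$. After a unitary change of variables
  from $\lambda$ to $t$, it is lower triangular, with diagonal entries
  $b_j\gg1$ whose product is $a$. We integrate over $t_d,\dots,t_1$ in
  turn. By \eqref{eq:onevar}, the result is
  $\ll\prod_jb_j^{-\theta_j}\ll a^{-\sigma}$.
\end{proof}

The next lemma is where the cases $d=2$ and $d\ge3$ differ.

\begin{lemma}\label{lem:trace}
  For $x,z\in V$, define $Y:V\to V^2$ by
  $Y\al:=(\pi_0J_x\al,\pi_0J_z\al)$. If $d\ge3$ and $0<\sigma<1$, then
  $\EE_{x,z}\det(Y^*Y)^{-\sigma}<\infty$.
\end{lemma}

\begin{proof}
  We may assume that $f(x)f(z)\ne0$. Then $x$ is invertible, and
  $J_x^{-1}(1)=x^{-1}/2$. Let $\ell$ be a linear form of norm $1$ on
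  $\pi_0V$. The map
  \[V\to\pi_0V\oplus\CC,\qquad
  \beta\mapsto(\pi_0\beta,\,\ell(\pi_0J_zJ_x^{-1}\beta))\]
  is block triangular, and its determinant has absolute value
  $|\ell(\pi_0(z\circ x^{-1}))|/(2\sqrt d)$. We put $\beta=J_x\al$ and
  choose the best $\ell$. This gives
  \[\det(Y^*Y)\gg|f(x)|^2\,|\pi_0(z\circ x^{-1})|^2.\]
  The same holds with $x$ and $z$ exchanged. Taking the geometric mean
  of the two bounds and applying the Cauchy--Schwarz inequality, we
  find
  \begin{equation}\label{eq:twobounds}
    \EE_{x,z}\det(Y^*Y)^{-\sigma}\ll
    \EE_{x,z}|f(x)f(z)|^{-\sigma}|\pi_0(z\circ x^{-1})|^{-2\sigma}.
  \end{equation}

  Fix $x$, write $z$ in the form \eqref{eq:ginibre}, and put
  $v:=U^*x^{-1}U$. Then $f(z)$ depends only on $\lambda$, while
  \[|\pi_0(z\circ x^{-1})|=\Bigl|\pi_0(\diag(\lambda)\circ v)
  +\sum_{i<j}\Xi_{ij}\,\pi_0(E_{ij}\circ v)\Bigr|.\]
  The map $\pi_0$ does not change off-diagonal entries. The $(i,j)$
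  entry of $E_{ij}\circ v$ is $v_{ii}+v_{jj}$, and these three numbers
  for $1\le i<j\le3$ determine $v_{11}$. For $j\ge2$, choose
  $k\in\{2,3\}$ with $k\ne j$. Then the $(j,k)$ entry of
  $E_{1k}\circ v$ is $v_{j1}$. Therefore, if $u$ is the first column
  of $U$,
  \[\max_{i<j}|\pi_0(E_{ij}\circ v)|\gg
  \Bigl(\sum_j|v_{j1}|^2\Bigr)^{1/2}=|x^{-1}u|.\]
  By \eqref{eq:onevar}, the mean of
  $|\pi_0(z\circ x^{-1})|^{-2\sigma}$ over $\Xi$ is
  $\ll|x^{-1}u|^{-2\sigma}\le|x|^{2\sigma}$. So \eqref{eq:twobounds}
  is
  \[\ll\EE_z|f(z)|^{-\sigma}\cdot\EE_x|x|^{2\sigma}|f(x)|^{-\sigma}.\]
  This is finite by H\"older's inequality and Lemma~\ref{lem:det} with
  a slightly larger $\sigma$.
\end{proof}

\section{Complex integrals}\label{sec:complex}

We have $D\otimes_\QQ\CC\cong V^r$, a Hermitian space of dimension $N$.
We define $J_x$ and $f(x)=\det J_x$ on this algebra as before, and
$\tr$ is the sum of the traces of the $r$ components. For $\tau>0$
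and endomorphisms $g_1,g_2$ of the vector space $V^r$, put
\[I_\tau(g_1,g_2):=\EE_{\al}\,\Psi(\tau g_2J_\al g_1)^2.\]

Let $g^t$ be the adjoint of $g$ for the bilinear form $\tr(xy)$. It
has the same singular values as $g$, and $J_\al^t=J_\al$. Hence
\begin{equation}\label{eq:symmetry}
  I_\tau(g_1,g_2)=I_\tau(g_2^t,g_1^t).
\end{equation}

Next, we use $\Psi(Z)=\EE_xe^{-\pi|Zx|^2}$ for both factors $\Psi$, and
integrate over $\al$ first. Since $J_\al x=J_x\al$, we get, for
$0<\sigma<1$,
\begin{equation}\label{eq:dual}
  I_\tau(g_1,g_2)=\EE_{x,z}\Psi(\tau Y)
  \le\tau^{-2N\sigma}\,\EE_{x,z}\det(Y^*Y)^{-\sigma},
\end{equation}
where $Y\al:=(g_2J_{g_1x}\al,\,g_2J_{g_1z}\al)$. Dropping either
component of $Y$ does not increase $\det(Y^*Y)$. So
$\det(Y^*Y)\ge|\det g_2|^2|f(g_1x)f(g_1z)|$, and
\begin{equation}\label{eq:basic}
  I_\tau(g_1,g_2)\le\tau^{-2N\sigma}|\det g_2|^{-2\sigma}
  \bigl(\EE_x|f(g_1x)|^{-\sigma}\bigr)^2.
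\end{equation}

We use Berndtsson's theorem in the following form; see
\cite[Theorem~1]{Ber1} and also \cite{Ber2}. \emph{Let
  $\varphi(\omega,\al)$ be plurisubharmonic on $\CC\times\CC^N$, with
  $\varphi(\omega,e^{i\theta}\al)=\varphi(\omega,\al)$ for all
  $\theta\in\RR$, and let $e^{-\varphi(\omega,\cdot)}$ be integrable for
  all $\omega$. Then
  $-\log\int_{\CC^N}e^{-\varphi(\omega,\al)}\dd\al$ is a subharmonic
  function of $\omega$.}

\begin{lemma}\label{lem:complex}
  If $\tau\ge2$ and all singular values of $g_1,g_2$ lie in
  $[\tau^{-1},1]$, then
  \[I_\tau(g_1,g_2)\ll\tau^{-2N+\ep}|\det g_1g_2|^{-s}.\]
\end{lemma}

\begin{proof}
  We choose $\sigma$ with $2N(1-\sigma)\le\ep$.

  First let $d=2$. As $g_1$ has norm at most $1$, a change of
  variables and Lemma~\ref{lem:det} give
  \[\EE_x|f(g_1x)|^{-\sigma}\le|\det g_1|^{-2}\,\EE_x|f(x)|^{-\sigma}
  \ll|\det g_1|^{-2}.\]
  By \eqref{eq:basic}, we have
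  $I_\tau(g_1,g_2)\ll\tau^{-2N+\ep}|\det g_1|^{-4}|\det g_2|^{-2}$. By
  \eqref{eq:symmetry}, the same holds with the two exponents
  exchanged. The geometric mean of these bounds is our claim.

  Now let $d\ge3$. The quantity
  \[G:=I_\tau(g_1,g_2)\,|\det g_1g_2|^2\]
  is a continuous function of the positive definite operators
  $p_1:=g_1g_1^*$ and $p_2:=g_2^*g_2$. Such pairs form a complete,
  simply connected symmetric space of non-positive curvature. Its
  geodesics are
  \[t\mapsto(g_1e^{tS_1}g_1^*,\ g_2^*e^{tS_2}g_2)\]
  with Hermitian $S_1,S_2$. Along a geodesic,
  $\langle p_i^{\pm1}v,v\rangle$ is convex for every vector
  $v$. Therefore the compact set $\mathcal C$ defined by
  $\tau^{-2}\le p_1,p_2\le1$ is geodesically convex.

  We claim that $\log G$ is concave along geodesics. Indeed,
  \[\varphi(\omega,\al):=\pi|\al|^2
  -2\log\Psi(\tau e^{\omega S_2/2}g_2J_\al g_1e^{\omega S_1/2})\]
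  is plurisubharmonic, because $1/\Psi$ is a sum of squared absolute
  values of holomorphic functions of $(\omega,\al)$. It is invariant
  under $\al\mapsto e^{i\theta}\al$ and independent of the imaginary
  part of $\omega$. By Berndtsson's theorem, $-\log I_\tau$ is convex
  along the geodesic. The claim follows, since $\log\det p_1p_2$ is
  affine in $t$.

  The group $(\mathrm U(d)\times\mathrm U(1))^r$ acts unitarily on
  $V^r$, by $x\mapsto\zeta UxU^*$ in each component. For an element
  $k$ of this group, we have $k^*J_\al k=J_{U^*\al U}$. So $G$ and
  $\mathcal C$ are invariant under the isometry
  $(p_1,p_2)\mapsto(kp_1k^*,kp_2k^*)$. The points of $\mathcal C$ where
  $G$ is maximal thus form a non-empty, compact, convex and invariant
  set. By Cartan's fixed point theorem \cite[Corollary~II.2.8]{BH},
  one of them is fixed by the group.

  The scalar matrices and the matrices of trace zero in the $r$
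  components are $2r$ pairwise inequivalent irreducible
  representations. By Schur's lemma, we may therefore assume that
  $g_1$ and $g_2$ act on each of them by a positive scalar. Then $G$
  is a product over the components, and we may assume that $r=1$.

  So let $g_i=b_i\pi_{a_i}$ with $a_i>0$ and $0<b_i\le1$, and put
  $\tau':=\tau b_1b_2$. Then
  \[I_\tau(g_1,g_2)=I_{\tau'}(\pi_{a_1},\pi_{a_2}),\qquad
  \tau'^Na_1a_2=\tau^N\det g_1g_2\le\tau^N,\]
  and we must show that
  \begin{equation}\label{eq:invariant}
    I_{\tau'}(\pi_{a_1},\pi_{a_2})\ll\tau^\ep(\tau'^Na_1a_2)^{-2}.
  \end{equation}
  By \eqref{eq:symmetry}, we may assume that $a_1\ge a_2$.

  If $a_1\ge1$, then \eqref{eq:basic} and Lemma~\ref{lem:det} give the
  bound $O((\tau'^Na_1a_2)^{-2\sigma})$, which implies
  \eqref{eq:invariant}.

  If $a_1<1$, we use that, for every $Z$,
  \[\Psi(Z\pi_{a_1})=a_1^{-2}\det(\pi_{a_1}^{-2}+Z^*Z)^{-1}
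  \le a_1^{-2}\Psi(Z),\qquad \Psi(\pi_{a_2}Z)\le\Psi(\pi_0Z).\]
  With \eqref{eq:dual} and Lemma~\ref{lem:trace}, this yields
  \[I_{\tau'}(\pi_{a_1},\pi_{a_2})\le a_1^{-4}I_{\tau'}(1,\pi_0)
  \ll(a_1a_2)^{-2}\tau'^{-2N\sigma}.\]
  As $\tau'\le\tau$, this implies \eqref{eq:invariant} as well.
\end{proof}

\section{Real integrals}\label{sec:real}

The passage to real $\al$ relies on a uniform comparison of real and
complex sublevel sets. Its proof is in the spirit of Yomdin's analytic
parametrizations \cite{Yom}.

\begin{lemma}\label{lem:compare}
  Let $p:\RR^N\to\RR^l$ be a polynomial map of degree at most $k$, and
  suppose that $S:=\{\al\in[-1,1]^N\mid|p(\al)|\le1\}$ has volume
  $v>0$. Put $\LL:=\log(2+1/v)$. Then
  \[\vol\{\al\in\CC^N\mid|\al|\le C,\ |p(\al)|\le C\}
  \ge C^{-1}v^2\LL^{-2N},\]
  where $C$ depends only on $N,k,l$.
\end{lemma}

\begin{proof}
  In this proof, all constants depend only on $N,k,l$. We call a
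  semialgebraic set or function \emph{tame} if it is described by
  $O(1)$ polynomials of degree $O(1)$. By the Tarski--Seidenberg
  theorem, first-order constructions of bounded length preserve
  tameness. We refer to \cite[Chapter~2]{BCR} for basic facts on
  semialgebraic sets.

  First we construct a tame map $\phi:(0,1)^N\to S$ of the shape
  \begin{equation}\label{eq:chart}
    \phi_j(t)=\psi_j(t_1,\dots,t_{j-1})+\ell_jt_j,\qquad
    \ell_1\cdots\ell_N\gg v\LL^{-N},
  \end{equation}
  with constants $\ell_j>0$. We do this for all tame subsets $S$ of
  the cube, by induction on $N$, the case $N=0$ being trivial. Each
  fiber of $S$ over $[-1,1]^{N-1}$ consists of $O(1)$ points and
  intervals. Let $S_\ell$ be the tame set of base points whose fiber
  contains an open interval of length $\ell$. Then
  $v\ll\sum_\ell\ell\vol(S_\ell)$, summed over the powers $\ell\le2$ of
  $2$. The terms with $\ell<cv$ can be omitted for a small constant
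  $c>0$. So there is an $\ell_N$ with
  $\ell_N\vol(S_{\ell_N})\gg v/\LL$. We apply the induction hypothesis
  to $S_{\ell_N}$, and let $\psi_N$ be the least $b$ such that
  $(b,b+\ell_N)$ lies in the fiber over
  $(\phi_1,\dots,\phi_{N-1})$. This gives \eqref{eq:chart}.

  Next, let $g$ be any one of the components of $\phi$ or of
  $p(\phi)$. It is tame, and $|g|\le1$. Its graph lies in the zero set
  of a non-zero squarefree polynomial $\sum_jq_j(t)y^j$ of degree
  $O(1)$, and its discontinuities lie in a hypersurface of degree
  $O(1)$. Let $\Pi(t)$ be the product, over all these $g$, of the
  non-zero $q_j$, of the discriminant with respect to $y$, and of an
  equation of this hypersurface. We scale $\Pi$ so that the maximum of
  $|\Pi|$ on $[\frac13,\frac23]^N$ is $1$, attained at $t_0$, say. The
  coefficients of $\Pi$ are then $O(1)$. Hence $\Pi$ has no zero in
  the complex ball of radius $2\rho$ about $t_0$, for some $\rho$ with
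  $1\ll\rho<\frac16$.

  Let $B$ be the complex ball of radius $\rho$ about $t_0$. On $B$,
  the roots $y$ of $\sum_jq_j(t)y^j$ are distinct holomorphic
  functions. By continuity, $g$ agrees with one of them on
  $B\cap\RR^N$, and we extend $g$ to $B$ in this way. Factoring on
  complex lines through $t_0$ shows that $|q_j(t)|\asymp|q_j(t_0)|$ on
  $B$. At a root $y\ne0$, the two largest terms $q_j(t)y^j$ have
  comparable size, so that
  \[|y|\asymp|q_i(t_0)/q_j(t_0)|^{1/(j-i)}\]
  for some $i<j$ with $q_iq_j\ne0$. Thus the non-zero values of $|g|$
  on $B$ lie in $O(1)$ intervals, each with a bounded ratio of
  endpoints. As $B$ is connected, $|g|\ll|g(t_0)|\le1$ on $B$.

  By the identity theorem, the extension of $\phi$ to $B$ still has
  the shape \eqref{eq:chart}, and composing it with $p$ gives the
  extension of $p(\phi)$. So $\phi$ is injective on $B$, its real
  Jacobian is $(\ell_1\cdots\ell_N)^2$, and both $|\phi|$ and
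  $|p(\phi)|$ are $O(1)$. The set $\phi(B)$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:real}
  Let $\tau\ge2$, and let $g_1,g_2$ be real $N\times N$ matrices with
  all singular values in $[\tau^{-1},1]$. Then
  \[\int_{[-1,1]^N}\Psi(\tau g_2A_\al g_1)\dd\al
  \ll\tau^{-N+\ep}|\det g_1g_2|^{-s/2}.\]
\end{lemma}

\begin{proof}
  Denote the integrand by $\Psi_\al$ and the integral by $H$. On the
  cube, we have $\tau^{-2N}\ll\Psi_\al\le1$. By a dyadic decomposition,
  there is a $\lambda\in(0,1]$ such that $H\ll\lambda v\log\tau$, where
  $v$ is the volume of the part of the cube with
  $\Psi_\al\ge\lambda$. In particular, $\log(2+1/v)\ll\log\tau$. We
  apply Lemma~\ref{lem:compare} to $\lambda^{1/2}$ times the vector of
  all minors of $\tau g_2A_\al g_1$, and obtain
  \begin{equation}\label{eq:realcomplex}
    H^2\ll(\log\tau)^{2N+2}\int_{\al\in\CC^N,\ |\al|\le C}\Psi_\al^2\dd\al.
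  \end{equation}

  Let $\iota:\CC^N=D\otimes_\QQ\CC\to V^r$ be an isomorphism of
  algebras, and define the linear isomorphism $\iota':\CC^N\to V^r$ by
  $\al\cdot x=\tr(\iota'(\al)\iota(x))$. Then
  $A_\al=\iota'^{-1}J_{\iota'(\al)}\,\iota$. Let $c\ge1$ bound the
  norms of $\iota^{\pm1}$ and $\iota'^{\pm1}$. The singular values of
  $\iota g_1/c$ and $g_2\iota'^{-1}/c$ lie in
  $[(c^2\tau)^{-1},1]$. After identifying $\CC^N$ isometrically with
  $V^r$, the integral in \eqref{eq:realcomplex} is
  \[\ll I_{c^2\tau}(\iota g_1/c,\ g_2\iota'^{-1}/c).\]
  Now apply Lemma~\ref{lem:complex}.
\end{proof}

\section{Estimating $M(P)$ -- first step}\label{sec:first}

For a subspace $W\subset\RR^{2N}$ and $g\in\mathrm{GL}_{2N}(\RR)$, let
$\|g\|_W$ be the factor by which $g:W\to gW$ multiplies volumes.

We need one more property of $\Psi$. For real $Z$,
\[\Psi(Z)^{1/2}=\iint e^{-\pi(|x|^2+|y|^2)}e(y\cdot Zx)\dd x\dd y.\]
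So $\Psi$ is the Fourier transform of a probability measure on the
space of real matrices of a given size. The weight
$\prod_j\max\{0,1-|\al_j|\}$ has a non-negative Fourier transform and
is at least $2^{-N}$ on $\UU$. Integrating against it, we see that
\begin{equation}\label{eq:shift}
  \int_\UU\Psi(Z_0+Z(\al))\dd\al\le2^N\int_{[-1,1]^N}\Psi(Z(\al))\dd\al
\end{equation}
for every real $Z_0$ and every real $Z(\al)$ that is linear in $\al$.

\begin{lemma}\label{lem:local}
  Uniformly in $T\ge2$ and in the subspace $W$, we have
  \[\int_\UU\|a_Tu_\al\|_W^{-s}\dd\al\ll T^{(s-2)N+\ep}.\]
\end{lemma}

\begin{proof}
  Let $k:=\dim W$ and $\tau:=T^2$. Write $v=(Xv,Ev)$ for $v\in W$, so
  that $X^*X+E^*E=1$, and put $Z_\al:=E+A_\al X$. Since
  $|v|\ll|Xv|+|Z_\al v|$, we have
  \[|a_Tu_\al v|^2=T^{-2}|Xv|^2+T^2|Z_\al v|^2
  \gg T^{-2}(|v|^2+\tau^2|Z_\al v|^2).\]
  Taking determinants gives
  \begin{equation}\label{eq:jacobian}
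    \|a_Tu_\al\|_W^{-1}\ll T^k\,\Psi(\tau Z_\al)^{1/2}.
  \end{equation}

  Let $v_1,\dots,v_k$ be an orthonormal basis of $W$ consisting of
  eigenvectors of $X^*X$. Then the vectors $Xv_j$ are pairwise
  orthogonal, and so are the vectors $Ev_j$. Put
  $c_j:=\max\{|Xv_j|,\tau^{-1}\}$. We define symmetric $N\times N$
  matrices $g_1,g_2$ as follows.
  \begin{itemize}
  \item The matrix $g_1$ multiplies each non-zero $Xv_j$ by $c_j$, and
    the orthogonal complement of these vectors by $\tau^{-1}$.
  \item The matrix $g_2$ multiplies each $Ev_j$ with $c_j\le\frac12$
    by $c_j$, and fixes the orthogonal complement of these vectors.
  \end{itemize}
  All their eigenvalues lie in $[\tau^{-1},1]$. We have
  $\det g_1=\tau^{k-N}c_1\cdots c_k$ and
  $\det g_2\asymp c_1\cdots c_k$, whence
  \begin{equation}\label{eq:dets}
    T^k\det g_2\asymp T^N(\det g_1g_2)^{1/2}.
  \end{equation}

  For $y\in\RR^N$, the identity $Ev_j=Z_\al v_j-A_\al Xv_j$ gives
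  $|y\cdot Ev_j|\ll|Z_\al^*y|+c_j|y|$. If $c_j\le\frac12$, then
  $|Ev_j|\ge\frac12$. Therefore $|g_2^{-1}y|\ll|y|+\tau|Z_\al^*y|$, and
  \[\det(g_2^{-2}+\tau^2Z_\al Z_\al^*)\ll\det(1+\tau^2Z_\al Z_\al^*).\]
  Equivalently,
  $\Psi(\tau Z_\al)\ll(\det g_2)^2\,\Psi(\tau g_2Z_\al)$. We insert
  this and \eqref{eq:dets} into \eqref{eq:jacobian}, and use
  $\Psi^{s/2}\le\Psi$. After removing the constant term $\tau g_2E$ by
  \eqref{eq:shift}, we arrive at
  \[\int_\UU\|a_Tu_\al\|_W^{-s}\dd\al\ll
  T^{sN}(\det g_1g_2)^{s/2}\int_{[-1,1]^N}\Psi(\tau g_2A_\al X)\dd\al.\]
  Finally, $g_1^2\le XX^*+\tau^{-2}$ and $g_2A_\al$ has norm $O(1)$, so
  \[\Psi(\tau g_2A_\al X)\ll\Psi(\tau g_2A_\al g_1).\]
  The claim now follows from Lemma~\ref{lem:real}.
\end{proof}

\section{Estimating $M(P)$ -- second step}\label{sec:second}

Following \cite[\S5]{EMM}, we modify $h$ so that only a bounded number
of subgroups can compete for the maximum. Given $T\ge2$, choose
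$\Omega=\Omega(T)\ge2$ such that
$\Omega^{-1}\le\|a_Tu_\al\|_W\le\Omega$ for all $W$ and all
$\al\in\UU$. For a primitive subgroup $\Delta\subset\Lambda$ of rank
$k$, put
\[w(\Delta):=\Omega^{-3k(2N-k)}\covol(\Delta)^{-1},\qquad
h_T(\Lambda):=\max_\Delta w(\Delta).\]
Clearly $h(\Lambda)\ll_Th_T(\Lambda)$ and $h_T(\ZZ^{2N})=1$.

\begin{lemma}\label{lem:drift}
  There is a constant $C_\ep$, independent of $T$ and $\Lambda$, such
  that
  \[\int_\UU h_T(a_Tu_\al\Lambda)^s\dd\al
  \le C_\ep T^{(s-2)N+\ep}\,h_T(\Lambda)^s.\]
\end{lemma}

\begin{proof}
  Let $\mathcal F$ be the set of primitive $\Delta\subset\Lambda$ with
  $w(\Delta)\ge\Omega^{-2}h_T(\Lambda)$. By the choice of $\Omega$, for
  every $\al\in\UU$ the maximum defining $h_T(a_Tu_\al\Lambda)$ is
  attained at $a_Tu_\al\Delta$ for some $\Delta\in\mathcal F$.

  Suppose that $\Delta\ne\Delta'$ in $\mathcal F$ have the same rank
  $k$. Let $\Delta''$ be the saturation of $\Delta+\Delta'$ in
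  $\Lambda$. Then $\Delta\cap\Delta'$ and $\Delta''$ have ranks $k-i$
  and $k+i$ with $i\ge1$, and
  \[\covol(\Delta\cap\Delta')\covol(\Delta'')
  \le\covol(\Delta)\covol(\Delta')\]
  by \cite[Lemma~5.6]{EMM}. This gives
  \[w(\Delta\cap\Delta')\,w(\Delta'')\ge\Omega^{6i^2}w(\Delta)w(\Delta')
  \ge\Omega^2h_T(\Lambda)^2,\]
  which is impossible. So $\mathcal F$ has at most $2N+1$ elements. We
  apply Lemma~\ref{lem:local} to the span of each of them and add the
  results.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mean}]
  Fix $T$ so large that $C_\ep\le T^\ep$. Since $M(P)$ is increasing,
  we may assume that $P=T^j$ for an integer $j\ge1$. By
  \eqref{eq:commute},
  \[a_Tu_{\al_j}\cdots a_Tu_{\al_1}
  =a_Pu_{\al_1+T^{-2}\al_2+\dots+T^{2-2j}\al_j}.\]
  The lattice $u_\al\ZZ^{2N}$ depends only on $\al$ modulo
  $\ZZ^N$. Hence
  \[\int_\UU h_T(a_Pu_\al\ZZ^{2N})^s\dd\al
  =\int_{\UU^j}h_T(a_Tu_{\al_j}\cdots a_Tu_{\al_1}\ZZ^{2N})^s
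  \dd\al_j\cdots\dd\al_1.\]
  By $j$ applications of Lemma~\ref{lem:drift}, this is at most
  $P^{(s-2)N+2\ep}$. It remains to insert this bound into
  \eqref{eq:height}.
\end{proof}

\section{The final step}\label{sec:final}

We now apply the classical circle method. The hypothesis of the
theorem is $n\ge2s+1$. With
\[S_i(\al):=\sum_{\gamma\in\OO\cap P\BB_i}e(\al\cdot L_i(\gamma^2)),\]
we have
\begin{equation}\label{eq:circle}
  R(m;P)=\int_\UU S_1(\al)\cdots S_n(\al)\,e(-\al\cdot m)\dd\al.
\end{equation}
As $L_i$ is injective and
$(\gamma+\gamma')\circ(\gamma-\gamma')=2(\gamma^2-\gamma'^2)$,
Lemma~\ref{lem:mean} gives
\begin{equation}\label{eq:hua}
  \int_\UU|S_i(\al)|^{2s}\dd\al\ll P^{(2s-2)N+\ep}.
\end{equation}

For $Q\ge1$, let $\MM(Q)$ be the set of $\al\in\RR^N/\ZZ^N$ within
distance $Q/P^2$ of a point $a/q$ with $a\in\ZZ^N$ and $1\le q\le Q$.

\begin{lemma}\label{lem:weyl}
  There is a $c>0$ such that $S_i(\al)\ll P^NQ^{-c}$ for all
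  $\al\notin\MM(Q)$.
\end{lemma}

\begin{proof}
  We use Weyl's inequality in the following form
  \cite[Lemma~4.4]{GT}. If a sum of $e(\beta t^2+\beta't)$ over $H$
  consecutive integers has absolute value at least $H/B$, where
  $B\ge2$, then there is a positive integer $q\le B^{O(1)}$ such that
  $q\beta$ lies within $B^{O(1)}/H^2$ of an integer.

  Since $4\gamma=(1+\gamma)^2-(1-\gamma)^2$, there are
  $\nu_1,\dots,\nu_N\in\OO$ whose squares are linearly
  independent. Suppose that $|S_i(\al)|\ge P^N/B$ with $B\ge2$. For
  each $j$, the set $\OO\cap P\BB_i$ splits into $O(P^{N-1})$
  progressions with difference $\nu_j$ and length $O(P)$. One of them
  contributes $\gg P/B$. On it, the phase is a quadratic polynomial
  with leading coefficient $\al\cdot L_i(\nu_j^2)$. So this number
  lies within $B^{O(1)}/P^2$ of a fraction with denominator
  $B^{O(1)}$. The integral vectors $L_i(\nu_j^2)$ are linearly
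  independent, whence $\al\in\MM(B^{O(1)})$.
\end{proof}

Define
\[G_i(a/q):=q^{-N}\sum_{\gamma\in\OO/q\OO}e(a\cdot L_i(\gamma^2)/q),\qquad
V_i(\beta):=\int_{\BB_i}e(\beta\cdot L_i(\gamma^2))\dd\gamma.\]
Splitting $\gamma$ into residue classes modulo $q\le P$ gives
\begin{equation}\label{eq:approx}
  S_i(a/q+\beta/P^2)=P^NG_i(a/q)V_i(\beta)+O(q(1+|\beta|)P^{N-1}).
\end{equation}
Below, $\sum^*_a$ runs over the $a$ modulo $q$ with
$\gcd(a_1,\dots,a_N,q)=1$.

From now on, let $P=Q^{2N+4}$ with $Q\ge2$. The balls that make up
$\MM(Q)$ are then disjoint, of total measure
$O(Q^{2N+1}P^{-2N})$. So if we integrate a product of $k$ sums $S_i$ or
$\overline{S_i}$ over $\MM(Q)$, the error terms in \eqref{eq:approx}
contribute $O(P^{(k-2)N}Q^{-1})$.

\begin{lemma}\label{lem:tails}
  For $Q\ge2$, we have
  \[\sum_{q>Q}\sideset{}{^*}\sum_a\prod_{i=1}^n|G_i(a/q)|\ll Q^{-c/2},
  \qquad\int_{|\beta|>Q}\prod_{i=1}^n|V_i(\beta)|\dd\beta\ll Q^{-c/2}.\]
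\end{lemma}

\begin{proof}
  Restricting \eqref{eq:hua} to $\MM(Q)$ shows that
  \[\Bigl(\sum_{q\le Q}\sideset{}{^*}\sum_a|G_i(a/q)|^{2s}\Bigr)
  \Bigl(\int_{|\beta|\le Q}|V_i(\beta)|^{2s}\dd\beta\Bigr)\ll Q^\ep.\]
  Both factors are $\gg1$, so both are $O(Q^\ep)$.

  Lemma~\ref{lem:weyl} and \eqref{eq:approx} do not require any
  relation between $P$ and $Q$. We apply them at $\al=a/q$ and at
  $\al=\beta/P^2$, and let $P\to\infty$. This gives
  $G_i(a/q)\ll q^{-c}$ for reduced $a/q$, and
  $V_i(\beta)\ll(1+|\beta|)^{-c}$. On each dyadic range of $q$ or
  $|\beta|$, we use H\"older's inequality for $2s$ of the factors and
  these pointwise bounds for the others. Summing over the ranges
  proves the lemma.
\end{proof}

By H\"older's inequality, \eqref{eq:hua} and Lemma~\ref{lem:weyl}, the
complement of $\MM(Q)$ contributes $O(P^{(n-2)N+\ep}Q^{-c})$ to
\eqref{eq:circle}. On $\MM(Q)$, we use \eqref{eq:approx} and
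Lemma~\ref{lem:tails}. This gives the asymptotic formula of the
theorem, uniformly in $m$, with
\begin{align*}
  \Sing(m)&=\sum_{q\ge1}\sideset{}{^*}\sum_ae(-a\cdot m/q)
  \prod_{i=1}^nG_i(a/q),\\
  \Int(\mu)&=\int_{\RR^N}e(-\beta\cdot\mu)\prod_{i=1}^nV_i(\beta)\dd\beta.
\end{align*}
Both converge absolutely and uniformly. The sum over $a$ is
multiplicative in $q$, and by orthogonality the Euler factor at $p$ is
$\sigma_p(m)$. By Fourier inversion, $\Int$ is a continuous density for
the image under $F$ of Lebesgue measure on $\BB$. So $\Sing$ and $\Int$
are as stated in the theorem.

It remains to see that $n=2s$ is not enough. The solutions that we use
for $d=2$ are those pointed out in \cite[\S1]{AGHHLW}.

\begin{lemma}\label{lem:sharp}
  Let $n=2s$ and
  $F(\bg)=\sum_{i=1}^s(\gamma_i^2-\gamma_{s+i}^2)$. There is no
  constant $C$ such that
  $R(0;P)=(C\,\Int(0)+o(1))P^{(n-2)N}$ for all $\BB$.
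\end{lemma}

\begin{proof}
  For $d\ge3$, let $\nu_1=\nu_2=1$. For $d=2$, let $\nu_1,\nu_2,\nu_3$
  be a $K$-basis of the space $D_0$ of elements of reduced trace
  zero. In both cases, $(y_i)\mapsto\sum_i\nu_i\circ y_i$ is
  surjective. For $d=2$, this holds because central $y_i$ give $D_0$,
  while $y_i\in D_0$ give $K$. Let $\BB_i=\BB_{s+i}$ be the cube of
  small side $\eta$ centered at $\nu_i$. Then $F$ is a submersion on
  $\BB$, so $\Int(0)\ll\eta^{(n-1)N}$. Here and below, the constants
  are independent of $\eta$, and $P$ is large in terms of $\eta$.

  For $d\ge3$, the solutions with $\gamma_i=\gamma_{s+i}$ give
  $R(0;P)\gg\eta^{2N}P^{2N}$, whereas $\Int(0)\ll\eta^{3N}$.

  For $d=2$, there are $\gg(\eta P)^{9r}$ triples with
  $\gamma_i\in\OO\cap D_0\cap P\BB_i$. The sums
  $\gamma_1^2+\gamma_2^2+\gamma_3^2$ lie in $\OO\cap K$ and take
  $O((\eta P^2)^r)$ values. By the Cauchy--Schwarz inequality,
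  $R(0;P)\gg\eta^{17r}P^{16r}$, whereas $\Int(0)\ll\eta^{20r}$ and
  $(n-2)N=16r$.

  In both cases, the formula fails for small $\eta$.
\end{proof}

The theorem is now proved. For the corollary, take $\OO=M_d(\ZZ)$,
$F(\bg)=\gamma_1^2+\dots+\gamma_5^2$ and $\BB_i=[-1,1]^N$. The function
$\sigma_p$ extends to a continuous density for the image of Haar
measure under $F:M_d(\ZZ_p)^5\to M_d(\ZZ_p)$. It is therefore positive
at the image of any point where $F$ is a submersion. By Vaserstein's
theorem and compactness, $m-1$ is a sum of three squares in
$M_d(\ZZ_p)$ for every $m\in M_d(\ZZ_p)$. Completing these by
$\gamma_4=1$ and $\gamma_5=0$ gives such a point over $m$. So each
$\sigma_p$ has a positive minimum. By Lemma~\ref{lem:tails}, the
product of the $\sigma_p(m)$ over all large $p$ is uniformly close to
$1$. Hence $\Sing(m)\asymp1$.

The same construction for $m=0$, followed by scaling, gives a real
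zero of $F$ in the interior of $\BB$ at which $F$ is a
submersion. Hence $\Int(\mu)\asymp1$ for $\mu$ near $0$, and the
corollary follows from the theorem.

\begin{thebibliography}{BGHM22}

\bibitem[AGH+24]{AGHHLW}
N.~Arala, J.~R. Getz, J.~Hou, C.-H. Hsu, H.~Li, and V.~Y. Wang,
\emph{A nonabelian circle method}, arXiv:2407.11804 (2024).

\bibitem[Ber98]{Ber1}
B.~Berndtsson, \emph{Prekopa's theorem and Kiselman's minimum principle
  for plurisubharmonic functions}, Math. Ann. \textbf{312} (1998),
785--792.

\bibitem[Ber06]{Ber2}
B.~Berndtsson, \emph{Subharmonicity properties of the Bergman kernel
  and some other functions associated to pseudoconvex domains},
Ann. Inst. Fourier (Grenoble) \textbf{56} (2006), 1633--1662.

\bibitem[Ber15]{Ber3}
B.~Berndtsson, \emph{A Brunn--Minkowski type inequality for Fano
  manifolds and some uniqueness theorems in K\"ahler geometry},
Invent. Math. \textbf{200} (2015), 149--200.

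\bibitem[Bir62]{Birch}
B.~J. Birch, \emph{Forms in many variables},
Proc. Roy. Soc. London Ser. A \textbf{265} (1962), 245--263.

\bibitem[BCR98]{BCR}
J.~Bochnak, M.~Coste, and M.-F. Roy, \emph{Real algebraic geometry},
Springer, Berlin, 1998.

\bibitem[BH99]{BH}
M.~R. Bridson and A.~Haefliger, \emph{Metric spaces of non-positive
  curvature}, Springer, Berlin, 1999.

\bibitem[BGHM22]{BGHM}
P.~Buterus, F.~G\"otze, T.~Hille, and G.~Margulis, \emph{Distribution of
  values of quadratic forms at integral points}, Invent. Math.
\textbf{227} (2022), 857--961.

\bibitem[EMM98]{EMM}
A.~Eskin, G.~Margulis, and S.~Mozes, \emph{Upper bounds and asymptotics
  in a quantitative version of the Oppenheim conjecture}, Ann. of
Math. (2) \textbf{147} (1998), 93--141.

\bibitem[Gin65]{Gin}
J.~Ginibre, \emph{Statistical ensembles of complex, quaternion, and
  real matrices}, J. Math. Phys. \textbf{6} (1965), 440--449.

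\bibitem[GT12]{GT}
B.~Green and T.~Tao, \emph{The quantitative behaviour of polynomial
  orbits on nilmanifolds}, Ann. of Math. (2) \textbf{175} (2012),
465--540.

\bibitem[HKPV09]{HKPV}
J.~B. Hough, M.~Krishnapur, Y.~Peres, and B.~Vir\'ag, \emph{Zeros of
  Gaussian analytic functions and determinantal point processes},
University Lecture Series, vol.~51, Amer. Math. Soc., 2009.

\bibitem[KY26]{KY}
W.~Kim and K.~Yeon, \emph{On systems of quadratic forms in many
  variables}, arXiv:2611.40098 (2026).

\bibitem[Mac95]{Mac}
I.~G. Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd
ed., Oxford University Press, 1995.

\bibitem[RM18]{RM}
S.~L. Rydin~Myerson, \emph{Quadratic forms and systems of forms in many
  variables}, Invent. Math. \textbf{213} (2018), 205--235.

\bibitem[Vas86]{Vas}
L.~N. Vaserstein, \emph{Every integral matrix is the sum of three
  squares}, Linear and Multilinear Algebra \textbf{20} (1986), 1--4.

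\bibitem[Yom08]{Yom}
Y.~Yomdin, \emph{Analytic reparametrization of semi-algebraic sets},
J. Complexity \textbf{24} (2008), 54--76.

\end{thebibliography}

\end{document}
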